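\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\G}[1]{\mathcal G(\Hyp^{#1})}
\newcommand{\GG}{\mathbb G}
\newcommand{\JJ}{\mathbb J}
\newcommand{\Ib}{\overline{\mathrm I}}
\newcommand{\Isom}{\mathrm{Isom}^+}
\newcommand{\Ham}{\mathrm{Ham}}
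\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\setcounter{tocdepth}{1}

\title[Gauss maps beyond small principal curvatures]{Gauss maps of equivariant immersions beyond small principal curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
El Emam and Seppi characterized the Gauss maps of equivariant immersions in $\Hyp^{n+1}$ with principal curvatures in $(-1,1)$, by the Maslov class and, for nearly-Fuchsian representations, by Hamiltonian symplectomorphisms. For closed manifolds we extend both characterizations to principal curvatures in $(-\infty,1]$, without the nearly-Fuchsian assumption. This covers Lagrangian immersions of every signature. The non-degenerate ones of index at least two are shown to be embedded, with discrete holonomy. We then prove that the bound $1$ is optimal in the Hamiltonian characterization. For all $n\geq70$ and $\varepsilon>0$, some convex cocompact hyperbolic $(n+1)$-manifold contains two isotopic closed hypersurfaces, with principal curvatures less than $1+\varepsilon$, whose Gauss maps are embedded and not Hamiltonian isotopic.
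\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Gauss map of a hypersurface of $\Hyp^{n+1}$, which sends each point to its normal line in the space $\G{n+1}$ of oriented geodesics. Given a connected $n$-manifold $M$ and a representation $\rho\colon\pi_1(M)\to\Isom(\Hyp^{n+1})$, a $\rho$-equivariant immersion $G\colon\widetilde M\to\G{n+1}$ is called \emph{$\rho$-integrable} when some $\rho$-equivariant immersion in $\Hyp^{n+1}$ has $G$ as its Gauss map. We ask how far the known criteria for $\rho$-integrability extend when the principal curvatures are not small. Theorems \ref{thmA} and \ref{thmB} extend them, and Theorem \ref{thmE} shows where the extension has to stop.

\subsection{Context in the literature}

The space $\G{n+1}$ has a para-K\"ahler structure $(\GG,\JJ,\Omega)$, and Gauss maps are locally the same thing as Lagrangian immersions \cite{Anc}. El Emam and Seppi \cite{EES} solved the equivariant problem for \emph{Riemannian} immersions, those with $G^*\GG>0$, which correspond to principal curvatures in $(-1,1)$. They proved that an equivariant Riemannian Lagrangian immersion is $\rho$-integrable exactly when its Maslov class vanishes \cite[\S6]{EES}. For $M$ closed and $\rho$ nearly-Fuchsian, they also proved that the integrable Riemannian submanifolds of a quotient of the space of geodesics are the Riemannian members of a single Hamiltonian orbit \cite[\S7]{EES}. Both hypotheses are restrictive. Gauss maps of convex hypersurfaces need not be Riemannian, and by work of Davalo some quasi-Fuchsian groups are not nearly-Fuchsian (see \cite[\S1.2]{NSS}).

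Two other lines of work are relevant. The first goes back to Epstein \cite{Eps}. It studies hypersurfaces whose \emph{hyperbolic Gauss map} $G^+$, the final endpoint of $G$ in $\partial\Hyp^{n+1}=\Sph^n$, is a local diffeomorphism, by means of conformal metrics \cite{EGM,BEQ}. The second is the nearby Lagrangian conjecture, according to which a closed exact Lagrangian submanifold of the cotangent bundle of a closed manifold is Hamiltonian isotopic to the zero section. Its relation with spaces of $h$-cobordisms was developed in \cite{EG,Kra,AIS}, among others. The recent preprint \cite{OAI} gives a counterexample in $T^*(\Sph^9\times\Sph^{N-1})$, for some large $N$.

\subsection{Integrability of semibounded immersions}

We call a Lagrangian immersion $G$ \emph{semibounded} if near every point
\[
G^*\GG\geq -C\,(G^+)^*g_{\Sph^n}
\]
for some constant $C$. This holds whenever $G^*\GG$ has constant index, for instance if it is non-degenerate of any signature or positive semi-definite. It also holds whenever $G^+$ has constant rank (Lemma \ref{lem:semibounded}). The \emph{index} of a quadratic form is its number of negative directions.

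The Maslov class $\mu_G\in H^1(M,\R)$ is defined in \cite{EES} through the mean curvature of $G$, and identified there with the holonomy of a flat bundle. The second description makes sense for every equivariant Lagrangian immersion, and we take it as the definition. It agrees with the first in every non-degenerate signature (Proposition \ref{prop:meancurv}).

\begin{restatable}{thmx}{ThmA}\label{thmA}
Let $M^n$ be a closed manifold and $\rho\colon\pi_1(M)\to\Isom(\Hyp^{n+1})$ a representation.
\begin{enumerate}
\item A $\rho$-equivariant semibounded Lagrangian immersion $G$ is $\rho$-integrable if and only if $\mu_G=0$.
\item The immersions in (1) with $\mu_G=0$ are exactly the Gauss maps of $\rho$-equivariant immersions with principal curvatures in $(-\infty,1]$.
\end{enumerate}
If $G^*\GG\geq0$, then (1) holds without assuming that $M$ is closed.
\end{restatable}

\subsection{M\"obius manifolds}

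A \emph{M\"obius manifold} is an $n$-manifold $X$ with a local diffeomorphism $\mathrm{dev}\colon\widetilde X\to\Sph^n$ that is equivariant for a representation in $\Isom(\Hyp^{n+1})$, possibly not discrete. We set
\[
\mathcal G_X=\{(x,\ell)\in\widetilde X\times\G{n+1}\mid \ell\text{ ends at }\mathrm{dev}(x)\}/\pi_1(X).
\]
This is a para-K\"ahler manifold. A Lagrangian submanifold $\mathcal L\subset\mathcal G_X$ gives an equivariant immersion $\widetilde{\mathcal L}\to\G{n+1}$, so it has a Maslov class and may be semibounded or integrable. If $\rho$ is nearly-Fuchsian, or merely quasi-Fuchsian, one takes for $X$ the quotient of a component $\Omega_+$ of the domain of discontinuity. Remark \ref{rmk:hausdorff} compares $\mathcal G_X$ with the space used in \cite{EES}. We write $\Ham_c$ for the group of compactly supported Hamiltonian symplectomorphisms.

\begin{restatable}{thmx}{ThmB}\label{thmB}
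Let $X$ be a closed M\"obius manifold and $\mathcal L,\mathcal L'\subset\mathcal G_X$ closed connected semibounded Lagrangian submanifolds.
\begin{enumerate}
\item Suppose $\mathcal L$ is integrable. Then $\mathcal L'$ is integrable if and only if $\mathcal L'=\Phi(\mathcal L)$ for some $\Phi\in\Ham_c(\mathcal G_X)$.
\item Suppose $\pi_1(\mathcal L)$ and $\pi_1(\mathcal L')$ surject onto $\pi_1(X)$. Then both projections to $X$ are homotopic to diffeomorphisms, and $\mathcal L,\mathcal L'$ are in the same $\Ham_c(\mathcal G_X)$-orbit if and only if their Maslov classes agree in $H^1(X,\R)$.
\end{enumerate}
\end{restatable}

Complete Riemannian Lagrangian immersions are embedded \cite[\S5.3]{EES}. A similar rigidity holds in index at least two, although it fails in index one.

\begin{restatable}{thmx}{ThmC}\label{thmC}
Let $M^n$ be closed and $G\colon\widetilde M\to\G{n+1}$ a $\rho$-equivariant Lagrangian immersion. Suppose that $G^+$ is a local diffeomorphism and that $G^*\GG$ has index at least $2$ everywhere. Then $\rho$ is discrete and faithful, and $G^+$ is a diffeomorphism onto the whole domain of discontinuity $\Omega_\rho$.
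\end{restatable}

In this case, then, neither embeddedness nor any property of $\rho$ has to be assumed.

\begin{restatable}{corx}{CorD}\label{corD}
Let $M^n$ be closed, and let $G,G'$ be $\rho$-equivariant Lagrangian immersions whose induced metrics are non-degenerate of index at least $2$. Then both induce embeddings of $M$ in $\mathcal G_X$, for $X=\Omega_\rho/\rho(\pi_1(M))$. Their images are in the same $\Ham_c(\mathcal G_X)$-orbit if and only if $\mu_G=\mu_{G'}$.
\end{restatable}

\subsection{Optimality of the curvature bound}

The statement one would like has no hypothesis on curvature: the closed integrable submanifolds of $\mathcal G_X$ form one Hamiltonian orbit. Both inclusions in this statement are false. It is easy to see that the orbit always contains non-integrable submanifolds (Proposition \ref{prop:nonintegrable}). The failure of the other inclusion is the hardest result of the paper.

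Let $Y=\Hyp^k/\Gamma$ be a closed oriented hyperbolic manifold, with $k\leq n-2$, and let $\Gamma$ act on $\Hyp^{n+1}\subset\R^{k,1}\oplus\R^{n+1-k}$ through the first summand. The conformal boundary of $\Hyp^{n+1}/\Gamma$ is the M\"obius manifold $X=Y\times\Sph^{n-k}$. The \emph{tubes}, that is, the hypersurfaces at constant distance from $Y$, are convex and have a common Gauss image $\mathcal L_0\subset\mathcal G_X$.

\begin{restatable}{thmx}{ThmE}\label{thmE}
For every $n\geq70$ and $\varepsilon>0$ there exist a closed hyperbolic $17$-manifold $Y=\Hyp^{17}/\Gamma$ and a closed embedded hypersurface in $\Hyp^{n+1}/\Gamma$ such that:
\begin{enumerate}
\item it is isotopic to the tubes, and its principal curvatures are less than $1+\varepsilon$;
\item its Gauss map is an embedding in $\mathcal G_X$, where $X=Y\times\Sph^{n-17}$;
\item the image of its Gauss map is not in the $\Ham_c(\mathcal G_X)$-orbit of $\mathcal L_0$.
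\end{enumerate}
An immersed hypersurface with principal curvatures in $(-1-\varepsilon,1+\varepsilon)$ has the same Gauss map.
\end{restatable}

So the uniqueness of the Hamiltonian orbit, which holds for principal curvatures at most $1$, fails for every larger bound. Since $\mathcal G_X\cong T^*X$, we also obtain counterexamples to the nearby Lagrangian conjecture in every dimension $n\geq70$. The groups in Theorem \ref{thmE} preserve a subspace of high codimension. For nearly-Fuchsian representations, and in low dimensions, we do not know whether all closed integrable submanifolds lie in one orbit.

\subsection{Overview of the proofs}

Theorems \ref{thmA} and \ref{thmB} are elementary. Semiboundedness says that focal points stay away from the final endpoints of the normal lines, so the normal evolution eventually removes all singularities. When $G^+$ is a local diffeomorphism this is the usual rescaling in Epstein's construction \cite{Eps,EGM}. In $T^*X$ the same condition becomes semiconcavity, and a short Hamiltonian flow makes $\mathcal L$ transverse to the fibres. Theorem \ref{thmC} comes from a mountain pass argument in which two negative directions are used to lower a path, as in \cite{FG}.

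The strategy for Theorem \ref{thmE} is that of \cite{OAI}. One starts from a non-trivial family of $h$-cobordisms, separates the branches of a Lagrangian immersion by an exponential rescaling, and transports a generating function along a hypothetical isotopy. The description of functions with one critical point through $G/O$ is Kragh's \cite{Kra}. We add three things. The Lagrangian is realized by hypersurfaces bounding a family of discs. These discs are spread along a horosphere, which brings the curvature down to $1+\varepsilon$. Finally, the obstruction is detected in homology, at the prime $5$, so that it survives over a base which is not a sphere. No result of \cite{OAI} is used in the proof.

\subsection*{Organization of the paper}

Section \ref{sec:geodesics} fixes notation and discusses semibounded immersions. Sections \ref{sec:maslov} and \ref{sec:ham} prove Theorems \ref{thmA} and \ref{thmB}, and Section \ref{sec:inj} proves Theorem \ref{thmC} and Corollary \ref{corD}. Section \ref{sec:discs} contains the topology needed for Theorem \ref{thmE}, which is proved in Section \ref{sec:counter}.

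\section{The space of geodesics and the Gauss map}\label{sec:geodesics}

We first recall material from \cite[\S\S2, 3, 5]{EES}, rewritten in terms of null vectors.

\subsection{The para-K\"ahler structure}

We use the hyperboloid model $\Hyp^{n+1}\subset\R^{n+1,1}$. A unit tangent vector $v$ at $m$ is encoded by the future null vectors $\xi^\pm=m\pm v$, which satisfy $\langle\xi^+,\xi^-\rangle=-2$. The geodesic flow $\varphi_t(\xi^+,\xi^-)=(e^t\xi^+,e^{-t}\xi^-)$ makes $T^1\Hyp^{n+1}\to\G{n+1}$ a principal $\R$-bundle, with connection form
\[
\omega=\langle dm,v\rangle=-\tfrac12\langle d\xi^+,\xi^-\rangle .
\]
The kernel of $\omega$ consists of the pairs $(\dot\xi^+,\dot\xi^-)$ in the Euclidean space $W=\{\xi^+,\xi^-\}^\perp$. It is identified with the tangent space of $\G{n+1}$. There $\GG$ is the quadratic form $\langle\dot\xi^+,\dot\xi^-\rangle$, we have $\JJ(\dot\xi^+,\dot\xi^-)=(\dot\xi^+,-\dot\xi^-)$, and $\Omega=\GG(\cdot,\JJ\cdot)$. With these conventions $\Omega$ pulls back to $-d\omega$.

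\subsection{Flat lifts and fronts}

A Lagrangian immersion $G$ of a simply connected manifold therefore has a \emph{flat lift} $\zeta=(\xi^+,\xi^-)$ to $T^1\Hyp^{n+1}$, meaning that $\zeta^*\omega=0$. It is unique up to the geodesic flow. The differentials $d\xi^\pm$ take values in $W$, and we put
\[
\Ib=G^*\GG=\langle d\xi^+,d\xi^-\rangle,\qquad g^+=\langle d\xi^+,d\xi^+\rangle .
\]
The Lagrangian condition says that $\langle d\xi^+(\cdot),d\xi^-(\cdot)\rangle$ is symmetric. The form $g^+$ is the product of $(G^+)^*g_{\Sph^n}$ and a positive function.

The \emph{fronts} of $G$ are the maps $\sigma_t=\frac12(e^t\xi^++e^{-t}\xi^-)$. The immersions with Gauss map $G$ are precisely those fronts which are immersions. If $d\sigma_t(V)=0$ with $V\neq0$, then $d\xi^-(V)=-e^{2t}d\xi^+(V)$, and this vector is not zero because $G$ is an immersion. Hence
\begin{equation}\label{eq:focal}
d\sigma_t(V)=0,\ V\neq0\quad\Longrightarrow\quad \Ib(V,V)=-e^{2t}g^+(V,V)<0 .
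\end{equation}
If $\sigma_0$ is an immersion, with unit normal $\nu$ and shape operator $B=-D\nu$, then
\begin{equation}\label{eq:shape}
d\xi^\pm=d\sigma_0\circ(\id\mp B),\qquad d\sigma_t=d\sigma_0\circ(\cosh(t)\,\id-\sinh(t)B).
\end{equation}
So $\sigma_t$ is singular exactly where $\coth t$ is a principal curvature of $\sigma_0$. With this sign convention, convex hypersurfaces have non-positive principal curvatures for the outward normal.

\subsection{Semibounded immersions}

\begin{lemma}\label{lem:semibounded}
A Lagrangian immersion $G$ is semibounded in each of the following cases:
\begin{enumerate}
\item $G$ is the Gauss map of an immersion with principal curvatures at most $1$;
\item $\Ib$ has constant index;
\item $G^+$ has constant rank.
\end{enumerate}
\end{lemma}

\begin{proof}
Near any point $p$, some front is an immersion \cite[\S5.3]{EES}. Its principal curvatures $\lambda_1\leq\dots\leq\lambda_n$ are continuous. By \eqref{eq:shape}, the form $\Ib+Cg^+$ has eigenvalues $1-\lambda_i^2+C(1-\lambda_i)^2$. If $\lambda_i\leq1$, this is non-negative for all $C\geq1$, which proves (1). If $\lambda_i(p)\neq1$, it is positive near $p$ for large $C$. So it suffices to show that $\lambda_i(p)=1$ implies $\lambda_i\leq1$ near $p$.

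The index of $\Ib$ is the number of $i$ with $|\lambda_i|>1$, and the rank of $G^+$ is the number of $i$ with $\lambda_i\neq1$. Both conditions are open. If one of these numbers is constant, no further $i$ can satisfy the corresponding condition near $p$.
\end{proof}

\section{Equivariant integrability: the Maslov class}\label{sec:maslov}

\subsection{The Maslov class in arbitrary signature}

Let $G\colon\widetilde M\to\G{n+1}$ be a $\rho$-equivariant Lagrangian immersion. It has an equivariant lift $s\colon\widetilde M\to T^1\Hyp^{n+1}$, since every principal $\R$-bundle over $M$ has a section. The form $s^*\omega$ is closed and descends to $M$. The other equivariant lifts are $\varphi_f\circ s$ with $f\in C^\infty(M)$, and $(\varphi_f\circ s)^*\omega=s^*\omega+df$.

\begin{defi}
The \emph{Maslov class} of $G$ is $\mu_G=[s^*\omega]\in H^1(M,\R)$.
\end{defi}

Thus $\mu_G=0$ if and only if the flat lifts of $G$ are equivariant. The next statement shows that $\mu_G$ extends the class of \cite{EES}. The formula in its proof is proved in \cite[\S6.3]{EES} in the Riemannian case; see also \cite{Anc}.

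\begin{prop}\label{prop:meancurv}
If $\Ib$ is non-degenerate and $\overline{\mathrm H}$ is the mean curvature vector of $G$, then $G^*(\Omega(\overline{\mathrm H},\cdot))$ represents $\mu_G$.
\end{prop}

\begin{proof}
Take a flat lift $\zeta$ and local coordinates. The Levi-Civita connection of $\GG$ is obtained by projecting the flat derivative of pairs $(\xi^+,\xi^-)$ to $W\oplus W$ \cite[\S6.3]{EES}. So the second fundamental form of $G$ satisfies
\[
C_{abc}:=\Omega(\overline{\mathrm{II}}(\partial_a,\partial_b),\partial_c)=\tfrac12\big(\langle\xi^-_{ab},\xi^+_c\rangle-\langle\xi^+_{ab},\xi^-_c\rangle\big).
\]
Differentiating $\langle\xi_b^+,\xi_c^-\rangle=\langle\xi_c^+,\xi_b^-\rangle$ shows that $C$ is totally symmetric. Also $\Ib^{bc}\langle\xi^\pm_{ab},\xi^\mp_c\rangle=\partial_a\log|\det d\xi^\pm|$, where determinants are taken in an orthonormal frame of $W$. Hence
\[
\Omega(\overline{\mathrm H},\partial_a)=\tfrac1n\Ib^{bc}C_{abc}=\partial_af,\qquad f=\frac1{2n}\log\left|\frac{\det d\xi^-}{\det d\xi^+}\right| .
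\]
Replacing $\zeta$ by $\varphi_t\circ\zeta$ replaces $f$ by $f-t$. So $s=\varphi_f\circ\zeta$ does not depend on $\zeta$. It is therefore equivariant, and $s^*\omega=df$.
\end{proof}

\subsection{The first characterization}

\ThmA*

\begin{proof}
An equivariant immersion with Gauss map $G$ gives an equivariant flat lift, so $\mu_G=0$. Conversely, if $\mu_G=0$, all fronts are equivariant, and $\Ib$ and $g^+$ descend to $M$. If $\Ib\geq0$, every front is an immersion by \eqref{eq:focal}.

If $M$ is closed and $G$ is semibounded, then $\Ib+Cg^+\geq0$ on all of $M$ for a single constant $C$. By \eqref{eq:focal}, $\sigma_t$ is an immersion whenever $e^{2t}>C$. This proves (1). All later fronts are immersions too, so by \eqref{eq:shape} such a $\sigma_t$ has no principal curvature in $(1,\infty)$. Together with Lemma \ref{lem:semibounded}(1), this proves (2).
\end{proof}

\begin{example}
In positive index compactness is needed. Let $G(a)$ be the tangent line at $\gamma(a)$ to a unit speed horocycle $\gamma\colon\R\to\Hyp^2$. Then $\Ib=-da^2$. The fronts are $\sigma_t(a)=\cosh(t-a)\gamma(a)+\sinh(t-a)\gamma'(a)$, and $\sigma_t$ is singular at $a=t$.
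\end{example}

\section{Equivariant integrability: Hamiltonian symplectomorphisms}\label{sec:ham}

\subsection{The space of geodesics as a cotangent bundle}

Let $X$ be a M\"obius manifold. Fix an equivariant lift $\mathbf e$ of $\mathrm{dev}$ to the future light cone; this amounts to choosing a conformal metric on $X$. If $\ell$ ends at $\mathrm{dev}(x)$, let $s(x,\ell)=(\mathbf e(x),\eta)$ be the unit vector tangent to $\ell$ with $\xi^+=\mathbf e(x)$, and put
\[
p=-\tfrac12\langle d_x\mathbf e,\eta\rangle\in T_x^*\widetilde X .
\]
The vector $\eta$ is determined by its orthogonal projection to the image of $d_x\mathbf e$, which is arbitrary. So $(x,\ell)\mapsto(x,p)$ induces a diffeomorphism $\mathcal G_X\cong T^*X$. It identifies $s^*\omega$ with the tautological form $\lambda=p\,dx$. Consequently $\Omega=-d\lambda$, and the Maslov class of $\mathcal L\subset\mathcal G_X$ is $[\lambda|_{\mathcal L}]$.

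The point $m=\frac12(e^t\mathbf e+e^{-t}\eta)$ of $\ell$ satisfies
\begin{equation}\label{eq:busemann}
\log(-\langle\mathbf e(x),m\rangle)=-t,\qquad d_x\log(-\langle\mathbf e,m\rangle)=p ,
\end{equation}
where $m$ is held fixed in the derivative. The projection of $ds$ to $\ker\omega$ is $(d\mathbf e-\lambda\mathbf e,\,d\eta+\lambda\eta)$, so $\GG=\langle d\mathbf e,d\eta\rangle-2\lambda^2$. Differentiating the definition of $p$, we get in canonical coordinates
\begin{equation}\label{eq:metric}
\GG=-2\,dp\cdot dx-\langle\mathbf e_{ab},\eta\rangle\,dx^adx^b-2(p\,dx)^2 .
\end{equation}

\begin{remark}\label{rmk:hausdorff}
For nearly-Fuchsian $\rho$, the space $\mathcal G_\rho$ of \cite{EES} is the quotient of the set of geodesics that end in $\Omega_+$ \emph{or} start in $\Omega_-$. It contains $\mathcal G_X$, for $X=\Omega_+/\rho(\pi_1(M))$, as an open subset, but it is not Hausdorff. Indeed, write a geodesic as (final endpoint, initial endpoint). Let $\gamma$ be a loxodromic element of the group, with attracting and repelling points $a$ and $b$, and let $x_\pm\in\Omega_\pm$. Then $(x_+,\gamma^{-k}x_-)\to(x_+,b)$, while its translate $(\gamma^kx_+,x_-)$ tends to $(a,x_-)$. The Riemannian integrable submanifolds, and the isotopy between them built in \cite[\S7.3]{EES}, lie in $\mathcal G_X$. We read the theorem of El Emam and Seppi in $\mathcal G_X$, where cut-off functions are available.
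\end{remark}

\subsection{The second characterization}

\begin{lemma}\label{lem:transverse}
If $X$ is closed, every closed semibounded Lagrangian $\mathcal L\subset T^*X$ is Hamiltonian isotopic to a submanifold transverse to the fibres.
\end{lemma}

\begin{proof}
By \eqref{eq:metric}, the tangent vectors of $\mathcal L$ locally satisfy $\dot p\cdot\dot x\leq C|\dot x|^2$. Let $H=\frac12|p|^2$ for some metric on $X$, cut off far from $\mathcal L$, and let $\Psi_t$ be the flow of $(H_p,-H_x)$. Suppose $\Psi_{-t}(\mathcal L)$ is not transverse to the fibres, for a sequence $t\to0^+$. Passing to a subsequence, we find unit vectors $(\dot x,\dot p)$ tangent to $\mathcal L$, with base points converging in one chart, such that
\[
0=\dot x-t(H_{pp}\dot p+H_{px}\dot x)+O(t^2).
\]
Then $\dot x=tH_{pp}\dot p+O(t^2)$ and $|\dot p|\to1$. Since $H_{pp}>0$, we get $\dot p\cdot\dot x\geq ct$ for some $c>0$. But $|\dot x|^2=O(t^2)$, a contradiction.
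\end{proof}

\ThmB*

\begin{proof}
Hamiltonian isotopies preserve the class of $\lambda$. This gives the ``only if'' part of (2) and, with Theorem \ref{thmA}, the ``if'' part of (1).

For the remaining claims, Lemma \ref{lem:transverse} lets us assume that $\mathcal L\to X$ is a finite covering. We show that it has degree one. This is clear in case (2). In case (1) we have $\lambda|_{\mathcal L}=df$. If the degree were greater than one, the pairs $(z,z')$ of distinct points of $\mathcal L$ in a common fibre would form a closed manifold. At a maximum of $f(z)-f(z')$ the covectors $z$ and $z'$ would coincide, which is absurd.

So $\mathcal L$, and likewise $\mathcal L'$, is the graph of a closed $1$-form on $X$ representing its Maslov class. If the two forms differ by $du$, the translation by $du$ maps one graph to the other. It is the time-one map of a Hamiltonian, which we cut off away from the trace of the isotopy.
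\end{proof}

\subsection{Non-integrable Hamiltonian deformations}

Without semiboundedness, Theorem \ref{thmA}(1) and the ``if'' part of Theorem \ref{thmB}(1) fail for every $X$.

\begin{prop}\label{prop:nonintegrable}
Let $\mathcal L\subset\mathcal G_X$ be a Lagrangian submanifold and $U$ an open set meeting it. There is $\Phi\in\Ham_c(U)$ such that $\Phi(\mathcal L)$ is not integrable.
\end{prop}

\begin{proof}
Take a small oriented disc $\Delta\subset\mathcal L\cap U$ and two points $z_1,z_2\in\Delta$. Positive definite Lagrangian planes exist at every point. The linear symplectic group is connected and acts transitively on oriented Lagrangian planes. Cutting off quadratic Hamiltonians, we therefore find $\Phi$ fixing both points such that $\Phi|_\Delta$ is Riemannian at both, and its projection to $X$ preserves orientation at $z_1$ and reverses it at $z_2$.

Take a flat lift of $\Phi|_\Delta$, orient $W$, and let $J_t=\det(d\xi^++e^{-2t}d\xi^-)$. By \eqref{eq:focal}, $J_t(z_i)\neq0$ for all $t$, so $J_t(z_i)$ has the sign of $\det d\xi^+(z_i)$. These two signs are opposite. Hence every $J_t$ vanishes somewhere, and no front is an immersion.
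\end{proof}

Thus the observation in \cite[\S1.3]{EES}, that Hamiltonian images of integrable submanifolds are integrable without the Riemannian hypothesis, is valid only if singular fronts are allowed.

\section{Injectivity of the hyperbolic Gauss map}\label{sec:inj}

Let $G$ be as in Theorem \ref{thmC}, with a flat lift $(\xi^+,\xi^-)$. Then $g^+$ is a Riemannian metric on $\widetilde M$. By uniqueness of flat lifts, each $\alpha\in\pi_1(M)$ satisfies $\xi^+\circ\alpha=e^{t_\alpha}\rho(\alpha)\xi^+$ for a constant $t_\alpha$. So the Levi-Civita connection $\nabla$ of $g^+$ descends to $M$. The Hessian $\nabla^2\xi^+$ is orthogonal to $W$, and pairing it with $\xi^\pm$ gives
\[
\nabla^2\xi^+=\tfrac12(\Ib\,\xi^++g^+\xi^-).
\]
Write $g^+=e^{2u}g_0$ with $g_0$ invariant under $\pi_1(M)$. Norms and gradients below refer to $g_0$. For a future null vector $x$, define the non-negative functions
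\[
F=F_x=-\langle\xi^+,x\rangle,\qquad F_*=-e^{2u}\langle\xi^-,x\rangle .
\]
The formula for the Hessian, and the equation $\langle x,x\rangle=0$ expanded along $\R\xi^+\oplus\R\xi^-\oplus W$, give
\begin{equation}\label{eq:hess}
\nabla^2F=\tfrac12(F\,\Ib+F_*\,g_0),\qquad |dF|^2=FF_* .
\end{equation}

\begin{lemma}\label{lem:sublevel}
For every $x$ and $c>0$, the set $\{F_x<c\}$ is non-empty and connected.
\end{lemma}

\begin{proof}
Put $N=F+F_*>0$ and $a=F/N\in[0,1]$. There is a constant $C$ such that, at every point $p$ and for all vectors $Z$ shorter than a fixed constant, $|\nabla^2F|\leq CN$ and
\[
F(\exp^\nabla_pZ)\leq F(p)+dF(Z)+\tfrac12\nabla^2F(Z,Z)+CN(p)|Z|^3 .
\]
Indeed, for $p$ in a compact set this holds uniformly in $x$, by homogeneity in $x$. Deck transformations permute the functions $F_x$, and $F_*$ is determined by $F$ through \eqref{eq:hess}, so it holds for all $p$.

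Choose $\delta\in(0,3]$ such that $\Ib+\delta g_0$ has index at least $2$ everywhere. For a unit vector $w$ with $\Ib(w,w)<-\delta$ and for $s\in[0,1]$, set
\[
Z_s=s\sqrt a\,w-s^2N^{-1}\operatorname{grad}F .
\]
The second term has norm $s^2\sqrt{a(1-a)}$. By \eqref{eq:hess},
\begin{gather*}
dF(Z_s)\leq s|dF(w)|-s^2(1-a)F,\qquad N|Z_s|^3\leq8s^3F,\\
\nabla^2F(Z_s,Z_s)\leq\tfrac12s^2(1-a-\delta a)F+3Cs^3F .
\end{gather*}
Since $3(1-a)+\delta a\geq\delta$, there is $s_0>0$, independent of $p$ and $w$, such that
\begin{equation}\label{eq:descent}
F(\exp^\nabla_pZ_s)\leq(1-\delta s^2/8)F(p)+s|dF(w)|\qquad\text{for }0\leq s\leq s_0 .
\end{equation}

Now take a continuous path in $\widetilde M$. The $2$-planes on which $\Ib+\delta g_0$ is negative definite form an open subset of the Grassmann bundle, with non-empty connected fibres. So we can choose a continuous field of such planes along the path. In an orthonormal frame, the restriction of $dF$ to these planes is a path in $\R^2$. Approximate it by a path missing $0$, and choose $w$ continuously in the kernel of the approximation. Then $|dF(w)|$ is as small as we wish.

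By \eqref{eq:descent}, moving the path by $Z_{s_0}$ multiplies the maximum of $F$ on it (if positive) by at most $1-\delta s_0^2/16$. An endpoint in $\{F<c\}$ remains in this set as $s$ goes from $0$ to $s_0$. After finitely many steps the whole path lies in $\{F<c\}$. This proves both claims.
\end{proof}

\ThmC*

\begin{proof}
Let $x=\xi^+(p_0)$. The zeros of $F_x$ are the points with the same image as $p_0$ under $G^+$, and they are isolated. Choose a small closed ball around $p_0$ containing no other zero, and let $c>0$ be the minimum of $F_x$ on its boundary. By Lemma \ref{lem:sublevel}, $F_x\geq c$ outside the ball. So $G^+$ is injective, and $\xi^+$ stays away from the origin of $\R^{n+1,1}$.

For any future null vector $x'$, the lemma gives points $p_k$ with $\langle\xi^+(p_k),x'\rangle\to0$. Hence $G^+(p_k)\to[x']$, and the open set $G^+(\widetilde M)$ is dense in $\Sph^n$. The group $\pi_1(M)$ acts on it through $\rho$ freely, properly discontinuously and cocompactly. So $\rho$ is discrete and faithful, and $G^+(\widetilde M)$ is a closed subset of $\Omega_\rho$. Being dense, it equals $\Omega_\rho$.
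\end{proof}

\CorD*

\begin{proof}
Since $\ker d\xi^+\subset\ker\Ib$, Theorem \ref{thmC} applies. Thus $G^+$ and $G'^+$ induce diffeomorphisms $M\to X$, and $G,G'$ induce embeddings in $\mathcal G_X$. By equivariance the two diffeomorphisms give the same map on $H^1$. Now apply Lemma \ref{lem:semibounded} and Theorem \ref{thmB}(2).
\end{proof}

\begin{remark}
A tube around a closed totally geodesic submanifold of codimension two has a Gauss map of index one, and $G^+$ is an infinite cyclic covering of its image. So the bound on the index is sharp. For $n\geq3$, the Schouten tensor of $g^+$ is $-\Ib/2$ (see \cite{EGM}). Theorem \ref{thmC} then shows that a closed conformally flat manifold whose Schouten tensor has two positive eigenvalues everywhere has injective developing map. Compare the theorem of Schoen and Yau \cite{SY}, whose hypothesis is on the scalar curvature.
\end{remark}

\section{Families of discs and generating functions}\label{sec:discs}

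All families in this section are smooth and parametrized by compact manifolds. Homology has coefficients in the localization $\Z_{(5)}$ unless stated otherwise.

\subsection{Admissible families}

Let $Q=|y|^2-|z|^2$ on $\R^k=\R^{k_+}\times\R^{k_-}$, with $k_+\geq1$. Throughout, $\chi$ is a compactly supported function equal to $1$ on the unit ball.

\begin{defi}
A family $f_b\colon\R^k\to\R$, $b\in B$, is \emph{admissible} if $d(f_b-Q)$ is uniformly bounded, $1$ is a regular value of each $f_b$, and each $f_b$ is joined to $Q$ by a path with these two properties. Homotopies are always through admissible families.
\end{defi}

For large $R$, replacing $f$ by $Q+\chi(\cdot/R)(f-Q)$ changes neither the critical points nor the homotopy class. So we may assume that $f-Q$ has compact support. For large $R'$, the sets
\[
T_b=\{f_b\leq1,\ |z|\leq R'\},
\]
with corners rounded, then form a bundle of oriented $k$-discs. Let
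\[
\tau(f)\colon B\to\mathcal B_k:=B\Diff^+(D^k)
\]
be its classifying map. Up to homotopy it depends only on the homotopy class of $f$. If $Q$ is positive definite, two admissible families with isotopic families of sublevel sets $\{f_b\leq1\}$ are homotopic. This follows from isotopy extension and linear interpolation. We write $f\oplus Q'$ for the sum of $f$ and a quadratic form in new variables.

\begin{lemma}\label{lem:hurewicz}
Let $Z$ be simply connected. Suppose that for $r\leq16$ the module $\pi_r(Z)\otimes\Z_{(5)}$ is free of finite rank, and vanishes unless $4$ divides $r$. Then the Hurewicz map $\pi_{17}(Z)\otimes\Z_{(5)}\to H_{17}(Z)$ is an isomorphism.
\end{lemma}

\begin{proof}
Localize at $5$ and let $P$ be the $16$th Postnikov section of $Z$. The relative Hurewicz theorem gives an exact sequence
\[
H_{18}(P)\to\pi_{17}(Z)\to H_{17}(Z)\to H_{17}(P).
\]
The space $P$ is an iterated fibration of spaces $K(\Z_{(5)},4s)$. Up to degree $18$, the mod $5$ cohomology of such a space is generated by $\iota$, $P^1\iota$ and $\beta P^1\iota$, of degrees $4s$, $4s+8$ and $4s+9\geq13$. No product of such classes has degree $18$. By the Serre spectral sequence, $H^{18}(P;\mathbb F_5)=0$. Hence $H_{18}(P)=0$ and $H_{17}(P)$ is torsion-free. Rationally $P$ has homology only in degrees divisible by $4$, so $H_{17}(P)=0$.
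\end{proof}

\subsection{A non-trivial family of discs}

Let $\mathcal H_m$ be the path component of the function $t$ in the space of functions $g(t,x)$ on $\R\times\R^m$ that equal $t$ outside a compact set and have $0$ as a regular value. The functions with a given sublevel set $\{g\leq0\}$ form a convex set. So $\mathcal H_m$ is a model for the space of trivial $h$-cobordisms on $D^m$, that is, for the classifying space of the concordance group $C(D^m)$. We use the following results.

\begin{theorem}\label{thm:cited}
Let $\mathcal H_m\to\mathcal H_{m+1}$ be the stabilization given by the product with an interval.
\begin{enumerate}
\item \emph{(Igusa \cite{Igu}.)} It is $(l+1)$-connected if $m\geq\max(2l+7,3l+4)$. In particular it is onto on $\pi_{17}$ for $m\geq52$, and bijective on $\pi_r$, $r\leq17$, for $m\geq55$.
\item \emph{(Waldhausen--Jahren--Rognes \cite{WJR}.)} For $r\geq1$, the stable value of $\pi_r(\mathcal H_m)$ is $\pi_{r+1}\mathrm{Wh}^{\Diff}(*)$. It vanishes for $r=1$.
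\item \emph{(Rognes \cite{Rog}; see also \cite[Table 1]{BM}.)} For $r\leq17$, the module $\pi_{r+1}\mathrm{Wh}^{\Diff}(*)\otimes\Z_{(5)}$ is $\Z_{(5)}$ if $r=4,8,12,16$, is $\Z/5$ if $r=17$, and is zero otherwise.
\end{enumerate}
\end{theorem}

\begin{prop}\label{prop:exotic}
For $q\geq53$ there is an admissible family $u_\beta\colon\R^q\to\R$, $\beta\in\Sph^{17}$, for the form $|w|^2$, with the following properties. It equals $|w|^2$ for $\beta$ outside a closed disc $D\subset\Sph^{17}$. For every non-degenerate diagonal form $Q'$ with coefficients $\pm1$ and at least three positive squares,
\[
\tau(u\oplus Q')_*[\Sph^{17}]\neq0 .
\]
\end{prop}

\begin{proof}
Given $Q$ on $\R^k$, choose a chart $(t,x)\in(-\delta,\delta)\times\R^{k-1}$ in which $Q=1+t$. For a family $g$ in $\mathcal H_{k-1}$ and small $\epsilon$, let $Ig$ be equal to $1+\epsilon g(t/\epsilon,x)$ in the chart and to $Q$ elsewhere. The map $\tau\circ I$ is induced by the inclusion of $C(D^{k-1})$ in $\Diff^+(D^k)$, as the diffeomorphisms supported in a half-ball at the boundary. Since $\Diff^+(D^k)\simeq C(D^{k-1})\times\mathrm{SO}(k)$, it gives a splitting
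\begin{equation}\label{eq:split}
\pi_r(\mathcal B_k)=\pi_r(\mathcal H_{k-1})\oplus\pi_r(B\mathrm{SO}(k)).
\end{equation}

Define $S_\pm g\in\mathcal H_k$ as the function
\[
t\pm x'^2+\chi(x'/R)\,(g(t,x)-t),
\]
written in the coordinates $(t\pm x'^2,x,x')$. Here $R$ is so large that the derivative in $x'$, at fixed $(t,x)$, vanishes only at $x'=0$. For the same reason, linear interpolation is a homotopy from $Ig\oplus(\pm x'^2)$ to
\[
Q\pm x'^2+\chi\big(x'/(R\sqrt\epsilon)\big)(Ig-Q).
\]
In the chart $(t'=t\pm x'^2,x,x')$ this function is $1+\epsilon(S_\pm g)(t'/\epsilon,x,x'/\sqrt\epsilon)$. So for a suitable chart
\begin{equation}\label{eq:commute}
Ig\oplus(\pm x'^2)\simeq I(S_\pm g).
\end{equation}

If $Q$ is positive definite, $\{f+x'^2\leq1\}$ is the product of $\{f\leq1\}$ with an interval, with corners rounded. By \eqref{eq:split} and \eqref{eq:commute}, $S_+$ therefore acts on homotopy groups as the stabilization of Theorem \ref{thm:cited}. The involution $g\mapsto-g(-t,x)$ conjugates $S_+$ to $S_-$. So both are bijective on $\pi_{17}(\mathcal H_m)$ for $m\geq55$.

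By Theorem \ref{thm:cited} there is a class in $\pi_{17}(\mathcal H_{q-1})$ whose image under $S_+^3$ has order $5$. Represent it by a family $g_\beta$ equal to $t$ outside a disc, and put $u=Ig$. Add the squares of $Q'$ one at a time, three positive ones first. By \eqref{eq:split} and \eqref{eq:commute}, $\tau(u\oplus Q')$ has order $5$ in $\pi_{17}(\mathcal B_k)$. Here $k\geq56$, so $\mathcal B_k$ satisfies the hypothesis of Lemma \ref{lem:hurewicz}, by \eqref{eq:split}, Theorem \ref{thm:cited} and Bott periodicity. The lemma concludes the proof.
\end{proof}

\subsection{Families with one critical point}

The next proof uses Kragh's description of $G/O$ as a space of descending discs \cite{Kra}.

\begin{prop}\label{prop:onecrit}
Let $f$ be an admissible family over a closed oriented $17$-manifold $Y$, with $k_-\geq22$ and $k_+\geq k_-+22$. Suppose that each $f_b$ has exactly one critical point in $\{f_b<1\}$, and that it is non-degenerate. Then $\tau(f)_*[Y]=0$.
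\end{prop}

\begin{proof}
Write $i=k_-$, and assume that $f-Q$ has compact support. Choose $C>0$ with $f,Q>-C$ on this support, and then $R'$ large. Put
\[
T^-=\{Q\leq-C,\ |z|\leq R'\},\qquad P=\{Q\geq-C,\ |z|<R'\}.
\]
Then $P$ is contractible, while $T^-$ and $\partial P$ are homotopy equivalent to $\Sph^{i-1}$.

Choose fibrewise gradient-like fields on $T_b\setminus\operatorname{int}T^-$ that are tangent to $\{|z|=R'\}$. The descending discs $\Delta_b$ of the critical points form a linear disc bundle, neatly embedded fibrewise in $P$. By Morse theory with parameters, the bundle $(T_b)$ is isomorphic to the one obtained from $T^-$ by adding a closed tubular neighbourhood of $\Delta_b$ in $P$ and rounding corners. Since $T_b$ is contractible, $\Delta_b$ has dimension $i$ and $\partial\Delta_b\to\partial P$ has degree $\pm1$. We orient $\Delta_b$ so that the degree is $1$.

Let $\mathcal E$ be the space of neat embeddings $(D^i,\partial D^i)\to(P,\partial P)$ of degree $1$ on the boundary, and let $Z=\mathcal E\times_{\mathrm{SO}(i)}E\mathrm{SO}(i)$. The space $Z$ classifies such families of discs. The thickening just described involves only contractible choices, so it can be applied to the universal family. Hence $\tau(f)$ factors through $Z$ up to homotopy.

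By general position, the inclusion of $\mathcal E$ in the space of all maps of pairs of degree $1$ is $(k-2i-1)$-connected. As $P$ is contractible, the latter space is equivalent to the space $\mathrm{SG}(i)$ of self-maps of $\Sph^{i-1}$ of degree $1$, compatibly with the action of $\mathrm{SO}(i)$. Therefore
\[
\pi_r(Z)=\pi_r(\mathrm{SG}(i)/\mathrm{SO}(i))=\pi_r(G/O)\qquad\text{for }r\leq17 .
\]
In particular $Z$ is simply connected. In these degrees the $J$-homomorphism is onto at the prime $5$. So $\pi_r(G/O)\otimes\Z_{(5)}$ is $\Z_{(5)}$ for $r=4,8,12,16$, and zero otherwise. Lemma \ref{lem:hurewicz} gives $H_{17}(Z)=0$.
\end{proof}

\subsection{Transport of generating functions}

For a function $F(x,w)$ on $X\times\R^k$, let $\Crit(F)=\{\partial_wF=0\}$, and let $i_F\colon\Crit(F)\to T^*X$ be the map $(x,w)\mapsto(x,\partial_xF)$. A point of $\Crit(F)$ is \emph{regular} if $\partial_wF$ is a submersion there. On the regular part, $i_F$ is a Lagrangian immersion with $i_F^*\lambda=dF$. At a regular point, the fibre Hessian is non-degenerate exactly when $\Crit(F)\to X$ is a local diffeomorphism.

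The next lemma is a form of the theorem of Sikorav and Chekanov \cite{Sik,EG}. We give the proof because we need to control critical values and the behaviour at infinity.

\begin{lemma}\label{lem:transport}
Let $X$ be closed and $\Phi\in\Ham_c(T^*X)$. There are $a>0$ and a non-degenerate quadratic form $Q'$ with the following property. If $d(F-Q)$ is bounded, there is a homotopy $F_s$ starting at $F_0=F\oplus Q'$, with $d(F_s-Q\oplus Q')$ bounded, and there are bijections $\Crit(F)\to\Crit(F_s)$ that change values by less than $a$. For $s=1$ the bijection restricts to a diffeomorphism of the regular parts, and identifies $i_{F_1}$ with $\Phi\circ i_F$.
\end{lemma}

\begin{proof}
The statement is stable under composition. By fragmentation \cite{Ban} and subdivision of isotopies, we may assume that $\Phi$ is $C^1$-small and compactly supported in $T^*U$, for a chart $U=\R^n$. Then
\[
\Phi(x+\partial_\xi S,\ \xi)=(x,\ \xi+\partial_xS)
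\]
for a $C^2$-small function $S(x,\xi)$ supported in $B\times B$, where $B$ is a closed ball centred at $0$. Enlarge $B$ so that it contains all values of $\partial_\xi S$. Let $\chi_1(x,\upsilon)$ have compact support and equal $1$ near $B\times B$. Define
\[
F_{s_1,s_2}(x;w,\upsilon,\xi)=F(x+s_1\chi_1(x,\upsilon)\upsilon,\ w)-\xi\cdot\upsilon+s_2S(x,\xi),
\]
extended by $F(x,w)-\xi\cdot\upsilon$ outside $U$. We take $Q'=-\xi\cdot\upsilon$, and move $(s_1,s_2)$ from $(0,0)$ to $(1,0)$ and then to $(1,1)$. The bound on the differential is clear.

If $s_2=0$ or $x\notin B$, the critical equations in $(\xi,\upsilon)$ give $\upsilon=0$ and determine $\xi$. The remaining equation, the critical value and the covector are those of $F$. If $s_1=1$ and $x\in B$, put $x'=x+\upsilon$. The equations are
\[
x'=x+s_2\partial_\xi S(x,\xi),\qquad \xi=\partial_xF(x',w),\qquad \partial_wF(x',w)=0 .
\]
The first two are solved uniquely and transversally for $(x,\xi)$ in terms of $(x',w)$. The third defines $\Crit(F)$. The covector is $\xi+s_2\partial_xS$, and the value changes by $s_2(S-\xi\cdot\partial_\xi S)$, which is bounded independently of $F$.
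\end{proof}

\section{Immersions with principal curvatures larger than one}\label{sec:counter}

\ThmE*

Put $q=n-17\geq53$. Choose $T$ with $\coth(T/2)=1+\varepsilon$, and $\delta>0$ with $1+3\delta<\coth T$. Let $u$ and $D$ be given by Proposition \ref{prop:exotic}.

\subsection{Discs along a horosphere}

Consider a family of compact smooth domains $K_\beta$, $\beta\in\Sph^{17}$, in Euclidean or hyperbolic space. Let $r(\beta,\cdot)$ be the signed distance to $\partial K_\beta$, positive outside. We call the family \emph{separated} if the following holds. Whenever two distinct points $w_1,w_2\in\partial K_\beta$ have the same outward oriented normal geodesic, we have $\beta\in D$ and $\partial_\beta r(\beta,w_1)\neq\partial_\beta r(\beta,w_2)$.

The rescaling in the next lemma is the one used in \cite{OAI}.

\begin{lemma}\label{lem:euclid}
There is a positive function $R$ on $\Sph^{17}$ such that the family $K_\beta=R(\beta)\{u_\beta\leq1\}\subset\R^q$ is separated, and $r$ is smooth on $\{|r|\leq2\}$ with $\|\nabla^2r\|\leq\delta$.
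\end{lemma}

\begin{proof}
Let $r^0$ be the signed distance for $\{u_\beta\leq1\}$. Take $R=R_0e^{C\theta}$, where $\theta$ has no critical point in $D$. Then $r(\beta,w)=R\,r^0(\beta,w/R)$. At a boundary point $w=Rw^0$,
\[
\partial_\beta r=R\,\big(\partial_\beta r^0(\beta,w^0)-C\langle\nabla r^0,w^0\rangle\,d\theta\big).
\]
Suppose $w^0_1\neq w^0_2$ have the same oriented normal line, with direction $\nu$. Then $\beta\in D$, since otherwise the domain is a round ball. Also $w^0_1-w^0_2=l\nu$, where $|l|$ is bounded below by the width of a tubular neighbourhood, uniformly in $\beta$. So the two values of $\partial_\beta r/R$ differ by $-Cl\,d\theta$ plus a term bounded independently of $C$. This is not zero if $C$ is large. The other conditions hold once $R_0$ is large.
\end{proof}

Now view $\Hyp^{q+1}$ as the upper half-space $\{(w,h)\in\R^q\times(0,\infty)\}$. Let $\vartheta$ be a smooth convex function with $\vartheta=0$ on $(-\infty,0]$, $\vartheta'>0$ on $(0,\infty)$ and $\vartheta(1)=1$. Define
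\[
\widehat K_\beta=\{\vartheta(r(\beta,w))+(h-2)^2\leq1\}\subset\Hyp^{q+1},
\]
and let $\widehat r$ be the hyperbolic signed distance to its boundary.

\begin{lemma}\label{lem:horo}
The family $\widehat K_\beta$ is separated, and $\partial\widehat K_\beta$ has principal curvatures at most $1+3\delta$ for the outward normal.
\end{lemma}

\begin{proof}
Write the Euclidean outward unit normal as $(\alpha\nabla r,\alpha')$, with $\alpha\geq0$. The Hessian of the defining function is at least $-\delta\vartheta'$, and its gradient has norm at least $\vartheta'$. So the Euclidean principal curvatures $k_i$ are at most $\delta$. The hyperbolic ones are $\alpha'+hk_i\leq1+3\delta$.

Suppose two distinct boundary points have the same oriented normal geodesic. The horizontal momentum $(\alpha/h)\nabla r$ is constant along geodesics, so it is the same at both points. If it were zero, the geodesic would be vertical and the points would lie both in $\{h=3\}$ or both in $\{h=1\}$, so they would coincide. Hence $\alpha/h>0$ and $\nabla r$ agree at the two points. Their projections to $\R^q$ lie in $\{0<r\leq1\}$, on a line with direction $\nabla r$. So the nearest points $w_1,w_2\in\partial K_\beta$ have the same oriented normal line.

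If $w_1=w_2$, both points lie on the arc $\{\vartheta(r)+(h-2)^2=1,\ r>0\}$ in one vertical plane. This arc is convex in the Euclidean sense, so its hyperbolic curvature is at most $\alpha'<1$. By \eqref{eq:shape} its hyperbolic Gauss map is a local diffeomorphism from an interval to $\R$. It is therefore injective, a contradiction.

So $w_1\neq w_2$. On the boundary we have $\partial_\beta\widehat r=(\alpha/h)\,\partial_\beta r$. Moreover $\partial_\beta r$ is constant along normal segments, because $|\nabla r|=1$. The claim now follows from Lemma \ref{lem:euclid}.
\end{proof}

We identify $\Hyp^{q+1}$ with $\R^q\times\R$ by a coordinate $x'=x'(h)$ equal to $h-2$ near $[1,3]$. Let $u'_\beta$ equal $\vartheta(r)$ on $\{r\leq3/2\}$, be greater than $1$ elsewhere, and equal $|w|^2$ at infinity. Its sublevel sets $\{r\leq1\}$ are isotopic to those of $u$. Thus
\begin{equation}\label{eq:Khat}
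\widehat K_\beta=\{u'_\beta\oplus x'^2\leq1\},\qquad u'\simeq u .
\end{equation}

\subsection{The Lagrangian embedding}

Let $\kappa_0\colon\R^{17}\to\Sph^{17}$ be a smooth map which equals a point $*\notin D$ outside the open unit ball, and maps this ball diffeomorphically onto $\Sph^{17}\setminus\{*\}$. Let $\epsilon>0$ be small, to be fixed later. By residual finiteness there is a closed oriented hyperbolic manifold $Y=\Hyp^{17}/\Gamma$ with injectivity radius greater than $1/\epsilon$. For $o\in Y$, the map $\kappa=\kappa_0(\epsilon\exp_o^{-1})$, extended by $*$, is a map $Y\to\Sph^{17}$ of degree one. It is a local diffeomorphism over $D$. In hyperbolic space $\exp_o^{-1}$ has bounded first and second covariant derivatives, so
\begin{equation}\label{eq:slow}
|d\kappa|+|\nabla d\kappa|=O(\epsilon),
\end{equation}
with a constant independent of $Y$.

Write points of the hyperboloid $\Hyp^{q+1}$ as $m=(m_0,m')\in\R\times\R^{q+1}$. The map $(b,m)\mapsto(m_0b,m')$ identifies $Y\times\Hyp^{q+1}$ with $\Hyp^{n+1}/\Gamma$. For $X=Y\times\Sph^q$ we take $\mathbf e(b,v)=(b,v)$. Then $\mathcal L_0$ is the zero section of $\mathcal G_X=T^*X$. Let
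\[
\Sigma=\{(b,m)\mid m\in\partial\widehat K_{\kappa(b)}\},\qquad E(v,m)=\log(m_0-\langle m',v\rangle).
\]
The function $E(v,\cdot)$ is a Busemann function, and $-\nabla E$ is the unit vector pointing to $v$.

Choose $\delta_1>0$ such that $\widehat r$ is smooth on $\{|\widehat r|\leq2\delta_1\}$. Let $\psi$ be a smooth non-decreasing function, constant on $(-\infty,-\delta_1]$, with $\psi(0)=0$ and $\psi''(0)>0$, and such that $\psi'-1$ has the sign of its argument. On $\{\widehat r\leq\delta_1\}\subset X\times\Hyp^{q+1}$ put
\begin{equation}\label{eq:gf}
F(b,v;m)=\psi(\widehat r(\kappa(b),m))+E(v,m).
\end{equation}
The critical equation $\psi'\nabla\widehat r=-\nabla E$ says that $(b,m)\in\Sigma$ and that the outward normal geodesic of $\partial\widehat K_{\kappa(b)}$ at $m$ ends at $v$. These points are regular. Indeed, varying $v$ moves $\nabla E$ in all directions orthogonal to the normal, and $\psi''(0)>0$ provides the normal direction. So $i_F$ is a Lagrangian immersion, independent of $\psi$:
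\[
G\colon\Sigma\to T^*X,\qquad G(b,m)=(b,v;p_Y,p_S),\qquad p_Y=\kappa^*\partial_\beta\widehat r,\quad p_S=\partial_vE .
\]
It satisfies $G^*\lambda=dE$.

By \eqref{eq:busemann} applied in $\Hyp^{q+1}$, the pair $(v,p_S)$ determines the oriented normal geodesic at $m$. The family $\widehat K$ is separated and $d\kappa$ is invertible over $D$. Hence $G$ is injective, and so it is an embedding.

\subsection{The hypersurface}

The map $\varphi_{-E}\circ s\circ G$ gives an equivariant flat lift of $G$. Its fronts descend to maps
\[
\sigma_t=\Pi_t(b,v,p_Y,p_S,E)\colon\Sigma\to\Hyp^{n+1}/\Gamma,\qquad \Pi_t=\tfrac12(e^{t-E}\mathbf e+e^{E-t}\eta).
\]
On universal covers $\Pi_t$ is a smooth map that does not depend on $Y$ and commutes with the isometries of $\Hyp^{17}$. By \eqref{eq:busemann}, replacing $p_Y$ by $0$ gives the map $\overline\sigma_t(b,m)=(b,m_t)$, where $m_t$ is the normal evolution of $\partial\widehat K_{\kappa(b)}$ in $\Hyp^{q+1}$.

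Give $\Sigma$ the metric induced by the product metric. Since $1+3\delta<\coth T$, Lemma \ref{lem:horo} and \eqref{eq:shape} show that $m\mapsto m_t$ is an immersion for $t\in[0,T]$. So $|d\overline\sigma_t(V)|\geq c|V|$ for these $t$, with $c>0$ independent of $\epsilon\leq1$. The quantities $v$, $p_S$, $E$ and $\partial_\beta\widehat r$ are smooth functions of $(\kappa(b),m)$ on a fixed compact manifold. By \eqref{eq:slow} they are bounded in $C^1$, while $p_Y$ and its covariant derivative are $O(\epsilon)$. Hence $\sigma_t$ is $O(\epsilon)$-close to $\overline\sigma_t$ in $C^1$, uniformly for $t\in[0,T]$.

For small $\epsilon$, therefore, $\sigma_t$ is an immersion with Gauss map $G$ for all $t\in[0,T]$. By \eqref{eq:shape}, the principal curvatures of $\sigma_0$ are less than $\coth T<1+\varepsilon$. Those of $\sigma_{T/2}$ are less than $\coth(T/2)=1+\varepsilon$ in absolute value.

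The map $\overline\sigma_0$ is the inclusion of $\Sigma$. By \eqref{eq:slow}, $\Sigma$ has a tubular neighbourhood of width independent of $\epsilon$. For small $\epsilon$, the composition of $\sigma_0$ with the nearest point projection to $\Sigma$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. So $\sigma_0$ is an embedding isotopic to the inclusion. We fix such an $\epsilon$.

The region between $\Sigma$ and a large tube is a bundle over $Y$ with fibre $\Sph^q\times[0,1]$, hence an $h$-cobordism. The Whitehead group of $\Gamma$ vanishes \cite{FJ}, so this region is a product by the $s$-cobordism theorem. Thus $\sigma_0(\Sigma)$ is isotopic to the tubes. This proves (1), (2) and the last sentence of Theorem \ref{thmE}.

\subsection{Conclusion of Theorem \ref{thmE}}

\begin{proof}[Proof of (3)]
Suppose that some $\Phi\in\Ham_c(T^*X)$ maps $G(\Sigma)$ to the zero section. Let $a$ and $Q'$ be given by Lemma \ref{lem:transport}, and choose
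\[
A>a+\max\{|E(v,m)| : v\in\Sph^q,\ \beta\in\Sph^{17},\ m\in\widehat K_\beta\}.
\]
In \eqref{eq:gf} take $\psi(\delta_1)$ so large that $F>2A$ on $\{\widehat r=\delta_1\}$. This does not affect $G$. Extend $F$ to $X\times\R^{q+1}$ so that $F>2A$ on $\{\widehat r\geq\delta_1\}$ and $F=A(|w|^2+x'^2)$ outside a compact set. Then $\Crit(F)$ consists of a regular copy of $\Sigma$, on which $F<A-a$, and of points where $F>2A>A+a$.

Fix $v_0\in\Sph^q$ and put $f_b=F(b,v_0;\cdot)/A$. We have $f_b<1$ on $\widehat K_{\kappa(b)}$. On $\{0<\widehat r\leq\delta_1\}$, the function $f_b$ has positive derivative along the normal geodesics, because $\psi'>1$. So the family $\{f_b\leq1\}$ is isotopic to $\widehat K_{\kappa(b)}$. By \eqref{eq:Khat}, $f$ is admissible and homotopic to $\kappa^*(u\oplus x'^2)$.

Apply Lemma \ref{lem:transport} to $F$. The value $A$ is never a fibrewise critical value of $F_s$. After a linear change of the new variables, $f'_b=F_1(b,v_0;\cdot)/A$ is therefore admissible and homotopic to $\kappa^*(u\oplus Q'')$, for a diagonal form $Q''$ with coefficients $\pm1$. The part of $\Crit(F_1)$ below level $A$ is regular, and $i_{F_1}$ maps it diffeomorphically onto the zero section. So each $f'_b$ has exactly one critical point below level $1$, and it is non-degenerate.

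These properties persist when we add further squares to $f'$ and to $Q''$. We may thus assume the bounds on the numbers of squares in Propositions \ref{prop:exotic} and \ref{prop:onecrit}. Since $\kappa$ has degree one, the two propositions give
\[
0=\tau(f')_*[Y]=\tau(u\oplus Q'')_*[\Sph^{17}]\neq0 ,
\]
a contradiction.
\end{proof}

\end{document}
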